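\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\disp}{disp}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Jac}{Jac}
\newcommand{\FA}{\mathrm{FA}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\eps}{\varepsilon}

\title{Sharp fixed point theorems for higher rank lattices\\ acting on finite-dimensional CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an irreducible lattice in a semisimple Lie group of rank at least two has Farb's property $\FA_n$ for every $n$. The best previous general result was $\FA_{r-1}$, where $r$ is the rank. More generally, for irreducible higher rank lattices in products of real and $p$-adic groups, we determine the least dimension of a CAT(0) complex, and the least dimension of a complete CAT(0) space, on which the lattice acts without a fixed point. For lattices in simple groups we also show that an action on a finite-dimensional CAT(0) space has either almost fixed points or quasi-isometrically embedded orbits.
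\end{abstract}

\section{Introduction}

Throughout, $G=\prod_i G_i$ is a finite product in which each factor is of one of two kinds:
\begin{itemize}
\item \emph{real}: a connected noncompact simple real Lie group with finite centre;
\item \emph{$p$-adic}: the group of rational points of a connected, simply connected, isotropic, almost simple algebraic group over a finite extension of some $\mathbf Q_p$.
\end{itemize}
We call $G$ \emph{simple} if there is only one factor. Let $r_i$ be the rank of $G_i$, and let $M_i$ be its symmetric space or Bruhat--Tits building. We assume that $\rank G=\sum r_i\ge2$. We fix a lattice $\Gamma<G$ that is \emph{irreducible}, meaning that $\Gamma G_i$ is dense in $G$ for every $i$. By strong approximation, this setting includes the $S$-arithmetic groups in the main theorem of Farb \cite{Fa}.

All CAT(0) spaces are complete and all actions are isometric. The dimension $\dim X$ is the supremum of the covering dimensions of the compact subsets of $X$. A \emph{CAT(0) complex} is a piecewise Euclidean or piecewise hyperbolic CAT(0) polyhedral complex with finitely many isometry types of cells. It need not be locally finite, and actions on it are cellular. A group has \emph{property $\FA_n$} if each of its actions on a CAT(0) complex of dimension at most $n$ has a fixed point. Farb's \emph{strong $\FA_n$} asks the same for semisimple actions on CAT(0) spaces in which every open set has vanishing $\widetilde H_n$.

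\subsection*{Previous results}

Farb \cite[Theorem 1.1]{Fa} proved strong $\FA_{r-2}$ for $S$-arithmetic subgroups of a simply connected, absolutely almost simple group of rank $r\ge 2$ over a number field. His argument gives $r-1$, and it needs unipotent elements. Fr\k{a}czyk and Lowe \cite{FL} proved $\FA_{\lfloor n/8\rfloor-1}$ for cocompact lattices in $\SL_n(\R)$.

The best general result is the recent solution of Farb's conjecture by Bader, Bader, Bader and Sauer \cite[Corollary 1.17]{BBBS}: an irreducible lattice in a semisimple Lie group of rank $r$ with property (T) has $\FA_{r-1}$. They obtain the same bound for simple $p$-adic groups, where it is sharp. Their method applies to all contractible complexes, which we do not consider. For a cocompact lattice in $\SL_3(\R)$, these results give only Serre's property $\FA_1$.

More is known in special situations. The group $\SL_n(\Z)$, $n\ge3$, has strong $\FA_m$ for all $m$, by an argument attributed to Shalom in \cite{Fa}; see also \cite{CM} for boundedly generated groups. For lattices in products of at least two groups there are the superrigidity theorems of Monod \cite{Mo} and Gelander--Karlsson--Margulis \cite{GKM}. There are also rigidity theorems for special targets, such as Euclidean buildings \cite{Ma,GS}, cube complexes \cite{CFI}, hyperbolic spaces \cite{Ha}, and contractible manifolds of dimension less than that of the symmetric space \cite{BeF}.

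\subsection*{New results}

\begin{main}\label{A}
The group $\Gamma$ has property $\FA_n$ if and only if $n<r_i$ for every $p$-adic factor $G_i$. In particular, if all factors are real, then $\Gamma$ has $\FA_n$ for every $n$.
\end{main}

\begin{main}\label{B}
Every action of $\Gamma$ on a CAT(0) space of dimension less than $\min_i\dim M_i$ has a fixed point.
\end{main}

Theorem \ref{B} assumes neither semisimplicity of the action nor local compactness of the space. It is sharp, since $\Gamma$ fixes no point of any $M_i$. The same observation gives the ``only if'' part of Theorem \ref{A}. Farb's homological condition implies $\dim X\le n$, by (X1) below. So Theorem \ref{B} gives strong $\FA_n$ for all $n<\min_i\dim M_i$. This contains Farb's theorem, because each local rank is at least the global rank.

Fix a finite generating set $S$ of $\Gamma$ and put $\disp(x)=\max_{s\in S}d(x,sx)$. An action \emph{has almost fixed points} if $\inf\disp=0$.

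\begin{main}\label{C}
Suppose that $G$ is simple and that $\Gamma$ acts on a finite-dimensional CAT(0) space $X$. Then either the action has almost fixed points, or the orbit maps $\Gamma\to X$ are quasi-isometric embeddings.
\end{main}

For example, every lattice in $\SL_3(\R)$ fixes a point in every CAT(0) complex on which it acts, and in every CAT(0) space of dimension at most $4$. The main novelty of all three theorems is the case of simple $G$. For products, our arguments are close in spirit to \cite{Mo,GKM}.

\subsection*{Method}

We induce the action to $G$. If there are no almost fixed points, a split torus has positive drift (Section 3). This is a version of a theorem of Izeki \cite{Iz} on random walks, and we give a direct proof. Next, a subgroup of $G$ with an ergodic element in its centraliser acts transitively and isometrically on a subset of an ultralimit of $X$ (Section 4). This step adapts the displacement minimisation of \cite{Mo,GKM}, and plays the role of holonomy in Leeb's work \cite{Le}. A group locally isomorphic to $\SL_2(\R)$ cannot act nontrivially in this way in a Euclidean complex, which is the key to Theorem \ref{A}. For Theorem \ref{C}, we use the spectral gap of a Levi subgroup to turn almost everywhere estimates on Busemann functions into a lower bound for every element of $\Gamma$. A degree argument then completes the proof of Theorem \ref{B}.

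\section{Tools}

The letters $c,C$ denote positive constants that may change from line to line.

\subsection*{The group}

Let $A=\prod A_i$ be a maximal split torus, taken connected in the real factors. Let $P=Z_G(A)N$ be a minimal parabolic subgroup, with unipotent radical $N$. The quotient $Z_G(A)/A$ is compact. Choose a point $o\in M=\prod M_i$ in the flat of $A$, which is a special vertex in each building. Let $K$ be its stabiliser, and put $|g|=d(o,go)$. Then $G=KP=PK$, and $G=DAD$ for some compact set $D$ (Cartan decomposition).

Give $\Omega=\Gamma\backslash G$ its invariant probability measure. We identify functions on $\Omega$ with $\Gamma$-invariant functions on $G$. The group $G$ acts on them by $(hF)(g)=F(gh)$. Write $L^2_0$ for the functions of mean zero in $L^2(\Omega)$. We use the following known results.

\begin{itemize}
\item[(G1)] $\Gamma$ is finitely generated, and $\gamma\mapsto\gamma o$ is a quasi-isometric embedding \cite{LMR}.
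\item[(G2)] Every action of $\Gamma$ on a finite-dimensional Euclidean space has a fixed point. This is the vanishing of $H^1$ in \cite[Chapter IX]{Ma}.
\item[(G3)] Every $a\in A_i$ with $|a|>0$ acts ergodically on $\Omega$. This is the Howe--Moore theorem together with irreducibility.
\item[(G4)] Some compactly supported probability measure on $G$ has an averaging operator of norm less than $1$ on $L^2_0$. This is immediate if some $G_i$ has property (T), as happens when $G$ is simple and in Farb's setting. In general it follows from arithmeticity, property $(\tau)$ \cite{Cl}, and invariance under commensurability \cite[\S3]{KlM}; see also \cite[III.1.10--1.12]{Ma}.
\item[(G5)] If $G$ is simple, some tensor power of $L^2_0$ is contained in a multiple of the regular representation of $G$ \cite{Co,Oh}. Hence a discrete nonabelian free subgroup of $G$ has no almost invariant vectors in $L^2_0$.
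\end{itemize}

\begin{lemma}\label{conc}
Let $\mu$ be a probability measure on $G$ whose averaging operator $T$ has norm $\theta<1$ on $L^2_0$. Let $E\subset\Omega$ have measure at least $1/2$. Then, for all $g$ outside a set of measure at most $4\theta^{2n}$, there is $w\in(\operatorname{supp}\mu)^n$ with $gw\in E$.
\end{lemma}

\begin{proof}
If there is no such $w$, then $T^n1_E(g)=0$. But $T^n1_E$ is within $\theta^n$ in $L^2$ of a constant that is at least $1/2$.
\end{proof}

Put $\hgt(m)=d(m,\Gamma o)$ for $m\in M$, and $\hgt(g)=\hgt(go)$. Apply (G4) and Lemma \ref{conc} to a sublevel set of $\hgt$. This shows that $\hgt$ has exponential tails, so
\begin{equation}\label{Lp}
\hgt\in L^q(\Omega)\qquad\text{for all }q<\infty .
\end{equation}

\subsection*{The space}

We use \cite{BH} for basic CAT(0) geometry, together with the following results.

\begin{itemize}
\item[(X1)] $\dim X$ equals Kleiner's geometric dimension, and $\dim X\ge n$ if and only if $X$ contains a topological $n$-ball \cite{Kl}. An ultralimit of CAT(0) spaces of dimension at most $n$ has dimension at most $n$; see \cite[Theorem 1.3]{CL}.

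In particular, $\dim(\R\times X')>\dim X'$ when $\dim X'$ is finite. Also, suppose $X$ contains a closed $(n+1)$-ball. Extend its identification with the unit ball to a continuous map $\pi:X\to\R^{n+1}$. The boundary sphere is then nonzero in $\widetilde H_n(\pi^{-1}(\R^{n+1}\setminus0))$. So Farb's condition implies $\dim X\le n$.

\item[(X2)] A probability measure on a CAT(0) space with separable support and finite first moment has a barycentre. The barycentre is equivariant, satisfies Jensen's inequality for Lipschitz convex functions, and is $1$-Lipschitz for the Wasserstein distance $W_1$ \cite{St}.

\item[(X3)] Suppose $\Gamma$ acts on a separable finite-dimensional CAT(0) space and preserves no flat, where points count as flats. Then there is a measurable $\Gamma$-map $G/P\to\partial X$. This is \cite[Theorem 1.1]{BDL}, applied to the $\Gamma$-boundary $G/P$ (see \cite[\S2]{BF}).

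\item[(X4)] Let $u_n$ be an integrable cocycle of isometries of a CAT(0) space over an ergodic probability preserving transformation. Suppose $\ell=\lim\frac1n\int d(x_0,u_nx_0)$ is positive. Then almost surely there is a unique geodesic ray $\rho$ from $x_0$ with $d(u_nx_0,\rho(\ell n))=o(n)$ \cite{KaM}.
\end{itemize}

Let $b$ be a Busemann function of $\xi\in\partial X$. Its derivative at $z$ in the direction of $x$ is $-\cos\angle_z(x,\xi)$. By convexity,
\begin{equation}\label{firstvar}
b(x)\ge b(z)-d(z,x)\cos\angle_z(x,\xi).
\end{equation}

\section{Positive drift}

Let $\Gamma$ act on a CAT(0) space $X$, and fix $x_0\in X$. In all measurable constructions we replace $X$ by the closed convex hull of $\Gamma x_0$, which is separable.

Choose a Borel $\Gamma$-equivariant map $g\mapsto\gamma(g)$ from $G$ to $\Gamma$ with $|\gamma(g)^{-1}g|=\hgt(g)$. Put $f(g)=\gamma(g)x_0$. Since $|\gamma(g)^{-1}\gamma(gh)|\le2\hgt(g)+2|h|$, (G1) gives
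\begin{equation}\label{growth}
d(f(g),f(gh))\le C(1+\hgt(g)+|h|).
\end{equation}

Let $Y$ be the space of measurable $\Gamma$-maps $y:G\to X$ with $d(y(\cdot),f(\cdot))\in L^2(\Omega)$, modulo null sets. Write $d_2$ and $d_1\le d_2$ for its $L^2$ and $L^1$ metrics. As in \cite{Mo}, $(Y,d_2)$ is a CAT(0) space whose geodesics are defined pointwise. The group $G$ acts by $(hy)(g)=y(gh)$ and preserves both metrics. The action is continuous: as $h\to e$, the functions $d(y(g),y(gh))^2$ tend to zero in measure, and they are uniformly integrable by \eqref{Lp} and \eqref{growth}.

The \emph{drift} of $h\in G$ is
\[
\ell(h)=\lim_{n\to\infty}\tfrac1n d_1(f,h^nf).
\]
It satisfies $\ell(h)\le d_1(y,hy)$ for all $y\in Y$, and $\ell(h)\le C|h|$. It is conjugation invariant and subadditive on commuting elements, and $\ell(h^n)=|n|\ell(h)$.

The torus $A_i$ acts on its flat by a cocompact group of translations. So $\ell$ induces a seminorm on $\R^{r_i}$ that is invariant under the Weyl group. Since the Weyl group acts irreducibly, this seminorm is either zero or a norm. In the second case $\ell(a)\ge c|a|$ on $A_i$, and we call $G_i$ \emph{active}.

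\begin{proposition}\label{drift}
If $\dim X<\infty$ and the action has no almost fixed points, then some factor is active.
\end{proposition}

\begin{proof}
Take a counterexample $X$ of least dimension. Thus $\inf\disp>0$ and $\ell=0$ on $A$.

\emph{Step 1: the sublevel sets of $\disp$ are bounded.}
Otherwise there are points $x_n$ with $\disp(x_n)\le C$ and $R_n=d(x_0,x_n)\to\infty$. Let $z_n\in[x_0,x_n]$ be at distance $\sqrt{R_n}$ from $x_0$. By convexity,
\[
d(z_n,\gamma z_n)\le d(x_0,\gamma x_0)+R_n^{-1/2}d(x_n,\gamma x_n).
\]
So $\Gamma$ acts on an ultralimit $(X_\omega,z)$ of the pointed spaces $(X,z_n)$. This action has no almost fixed points, and $d(z,\gamma z)\le d(x_0,\gamma x_0)$ for all $\gamma$.

The segments $[x_0,x_n]$ converge to a line through $z$ on which every $\gamma$ has bounded displacement. Hence $\Gamma$ preserves the parallel set $\R\times X'$ of this line, and acts on the factor $\R$ by translations. These are trivial by (G2). The copy of $X'$ through $z$ is therefore invariant. It has smaller dimension than $X$, and its drift is at most that of $X$. This contradicts minimality.

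\emph{Step 2: a $P$-invariant convex function on $Y$.}
By (G2), $\Gamma$ preserves no flat. Let $\xi:G/P\to\partial X$ be given by (X3). Let $b_g$ be the Busemann function of $\xi(gP)$ that vanishes at $f(g)$. Define
\[
B(y)=\int_\Omega b_g(y(g))\,dg .
\]
This function is convex and $1$-Lipschitz for $d_1$, and $B(f)=0$. For $p\in P$ we have $b_g=b_{gp}+b_g(f(gp))$. Therefore
\[
B(py)=B(y)+\chi(p),\qquad\text{where }\chi(p)=B(pf).
\]
So $\chi:P\to\R$ is a continuous homomorphism, and $|\chi|\le\ell$. It vanishes on $A$, hence on $Z_G(A)$. It also vanishes on $N$, whose elements have $A$-conjugates tending to $e$. Thus $B$ is $P$-invariant.

\emph{Step 3: distant $G$-invariant convex sets.}
Since $G=PK$, the function
\[
\Psi(y)=\sup_{h\in G}B(hy)=\max_{k\in K}B(ky)
\]
is finite, Lipschitz, convex and $G$-invariant. We claim that it is unbounded below.

Let $y_t(g)$ be the point at distance $t$ from $f(g)$ on the ray to $\xi(gP)$. Then $B(y_t)=-t$. Let $N^-$ be the unipotent radical opposite to $N$. Choose $a\in A$ with $a^{-n}va^n\to e$ for all $v\in N^-$. Almost every $k\in K$ can be written $k=pv$ with $p\in P$ and $v\in N^-$. For such $k$,
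\[
B(ka^ny_t)=B(a^{-n}va^ny_t)\longrightarrow-t .
\]
The function $h\mapsto B(hy_t)$ is bounded, because $P\backslash G$ is compact. So $\int_KB(ka^ny_t)\,dk\le1-t$ for large $n$. The barycentre $\bar y$ of the orbit $Ka^ny_t$ is fixed by $K$. By Jensen's inequality, $\Psi(\bar y)=B(\bar y)\le1-t$. This proves the claim.

Let $f_t$ be the projection of $f$ to the nonempty closed convex $G$-invariant set $\{\Psi\le-t\}$. Then
\begin{equation}\label{ft}
d_1(f,f_t)\ge t,\qquad d_2(f_t,hf_t)\le d_2(f,hf)\quad\text{for all }h\in G .
\end{equation}

\emph{Step 4: return to $X$.}
Put $D_t(g)=d(f(g),f_t(g))$. By \eqref{ft}, $\int D_t\ge t$ and $\|hD_t-D_t\|_2\le2d_2(f,hf)$. By (G4), $\|D_t-\int D_t\|_2$ is bounded independently of $t$. Hence $D_t\to\infty$ in measure.

Let $V$ be a compact neighbourhood of $e$ in $G$. The map $V\to\Omega$ has fibres of bounded size. For $s\in S\cup\{e\}$, \eqref{ft} therefore gives
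\[
\int_V\!\int_V d(f_t(g),f_t(sg'))\,dg'\,dg\le\int_{V^{-1}sV}\int_V d(f_t(g),f_t(gh))\,dg\,dh\le C .
\]
By equivariance, $d(f_t(g),sf_t(g))\le d(f_t(g),f_t(sg'))+d(f_t(g'),f_t(g))$. It follows that $\int_V\disp(f_t(g))\,dg\le C$, independently of $t$.

So we can choose $g_t\in V$ with $\disp(f_t(g_t))$ bounded and $D_t(g_t)\to\infty$. Since $f(V)$ is bounded, the points $f_t(g_t)$ contradict Step 1.
\end{proof}

\section{Consequences of positive drift}

\subsection*{Homogeneous subsets}

\begin{proposition}\label{hom}
Let $H<G$ be a closed subgroup centralised by an element $a\in G$ that acts ergodically on $\Omega$. Then there are an ultralimit $X_\omega$ of $X$, with varying base points and no rescaling, and a continuous map $\phi:H\to X_\omega$ with the following properties. The pseudometric $\delta(h,h')=d(\phi(h),\phi(h'))$ is left invariant, and $\delta(e,h)\ge\ell(h)$ for all $h\in H$.
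\end{proposition}

\begin{proof}
The set
\[
Y_0=\{y\in Y: d_2(y,hy)\le d_2(f,hf)\text{ for all }h\in H\}
\]
is nonempty, convex and $a$-invariant. Put $\Delta_hy(g)=d(y(g),y(gh))$. Choose a countable dense subgroup $H_0<H$, and weights $c_h>0$ such that
\[
E(y)=\sum_{h\in H_0}c_h\|\Delta_hy\|_2^2
\]
is finite at $f$. Then $E$ is finite and $a$-invariant on $Y_0$. If $y''$ is the midpoint of $y$ and $y'$, then $0\le\Delta_hy''\le\frac12(\Delta_hy+\Delta_hy')$. Hence
\begin{equation}\label{par}
E(y'')\le\tfrac12E(y)+\tfrac12E(y')-\tfrac14\sum_{h\in H_0}c_h\|\Delta_hy-\Delta_hy'\|_2^2 .
\end{equation}

Let $(y_n)$ be a minimising sequence for $E$ in $Y_0$. By \eqref{par}, $\Delta_hy_n$ converges in $L^2(\Omega)$ for each $h\in H_0$. The sequence $(ay_n)$ is also minimising, so \eqref{par} shows that $\Delta_h(ay_n)=a\Delta_hy_n$ has the same limit. By ergodicity, this limit is a constant $\lambda(h)$. Note that $\lambda(h)\le d_2(f,hf)$.

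Pass to a subsequence along which all these limits hold almost everywhere. Choose $g\in G$ such that they hold at every point of $gH_0$. Then
\[
d(y_n(gh),y_n(gh'))\longrightarrow\lambda(h^{-1}h')\qquad(h,h'\in H_0).
\]
Let $X_\omega$ be an ultralimit of $(X,y_n(g))$, and put $\phi(h)=(y_n(gh))_n$ for $h\in H_0$. Since $\lambda(h)\le d_2(f,hf)$ and $X_\omega$ is complete, $\phi$ extends continuously to $H$. The resulting pseudometric $\delta$ is left invariant.

Finally, the functions $h\mapsto d_1(y_n,hy_n)$ are equicontinuous on $H$, since $y_n\in Y_0$. So they converge to $\delta(e,h)$ for every $h\in H$. Each of them is at least $\ell(h)$.
\end{proof}

\begin{corollary}\label{easy}
Suppose that $G_i$ is active.
\begin{enumerate}
\item[(a)] We have $\dim X\ge r_i$. If $X$ is CAT$(-1)$, then $r_i=1$.
\item[(b)] If $G_i$ is real and $G$ is not simple, then $\dim X\ge\dim M_i$.
\end{enumerate}
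\end{corollary}

\begin{proof}
(a) Let $H\cong\Z^{r_i}$ be a subgroup of $A_i$ acting on its flat as a lattice of translations. Let $a$ be any nontrivial element of $H$. By (G3), Proposition \ref{hom} applies, and $\phi$ is a bi-Lipschitz embedding of $\Z^{r_i}$. So an asymptotic cone of $X_\omega$ contains a bi-Lipschitz copy of $\R^{r_i}$. This cone has dimension at most $\dim X$ by (X1). It is an $\R$-tree if $X$ is CAT$(-1)$.

(b) Take $H=G_i$, and take $a\in A_j$ with $j\ne i$ and $|a|>0$. By the Cartan decomposition, $\delta(e,\cdot)$ is proper. Its zero set is therefore a compact subgroup $K'$. The map $\phi$ induces a continuous injection $G_i/K'\to X_\omega$, and $\dim G_i/K'\ge\dim M_i$. Now apply (X1).
\end{proof}

\subsection*{Opposite boundary points}

Suppose $G_i$ is active, and let $a\in A_i$ with $|a|>0$. Define the opposite parabolic subgroups
\[
Q^\pm=\{q\in G:\ (a^{\mp n}qa^{\pm n})_{n\ge0}\text{ is bounded}\}.
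\]
Apply (X4) to the cocycles $\gamma(g)^{-1}\gamma(ga^{\pm n})$. For almost every $g$ we get rays $\rho^\pm_g$ from $f(g)$ such that
\begin{equation}\label{track}
d\bigl(f(ga^{\pm n}),\rho_g^\pm(n\ell(a))\bigr)=o(n).
\end{equation}
Their endpoints $\xi^\pm(g)$ are measurable and $\Gamma$-equivariant in $g$.

Since $\hgt$ is integrable, $\hgt(ga^{\pm n})=o(n)$ almost everywhere. For $q\in Q^\pm$, \eqref{growth} then gives $d(f(gqa^{\pm n}),f(ga^{\pm n}))=o(n)$. So, after a change on a null set, $\xi^\pm$ factors through $G/Q^\pm$.

Let $b_g^\pm$ be the Busemann function of $\xi^\pm(g)$ that vanishes at $f(g)$. For $q\in Q^\pm$ put
\[
\kappa^\pm(q)(g)=b^\pm_g(f(gq)),\qquad \chi^\pm(q)=\int_\Omega\kappa^\pm(q).
\]
Then $b_g^\pm=b^\pm_{gq}+\kappa^\pm(q)(g)$. Hence $\kappa^\pm:Q^\pm\to L^2(\Omega)$ is a cocycle:
\[
\kappa^\pm(qq')=\kappa^\pm(q)+q\kappa^\pm(q').
\]
It is continuous, because $\|\kappa^\pm(q)\|_2\le d_2(f,qf)$. So $\chi^\pm$ is a continuous homomorphism.

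\begin{lemma}\label{opp}
We have $\chi^+(a)=-\ell(a)$. For almost every $g$, the points $\xi^+(g)$ and $\xi^-(g)$ are distinct, and for every $\eps>0$ the function
\[
x\mapsto b_g^+(x)+b_g^-(x)+\eps\, d(x,f(g))
\]
is bounded below on $X$.
\end{lemma}

\begin{proof}
By Birkhoff's theorem, $\frac1n b_g^+(f(ga^{\pm n}))\to\pm\chi^+(a)$ almost everywhere. With the plus sign, \eqref{track} gives $\chi^+(a)=-\ell(a)$. With the minus sign, it then gives $b^+_g(\rho_g^-(t))/t\to1$.

The right derivative of the convex function $b_g^+\circ\rho_g^-$ therefore tends to $1$. So there is a point $z$ on $\rho^-_g$ with $\angle_z(\xi^+(g),\xi^-(g))\ge\pi-\eps$. In particular the two points are distinct. For any $x\neq z$, the two angles $\angle_z(x,\xi^\pm(g))$ have sum at least $\pi-\eps$. Their cosines thus have sum at most $\eps$. By \eqref{firstvar},
\[
(b_g^++b_g^-)(x)\ge(b_g^++b_g^-)(z)-\eps\, d(z,x).\qedhere
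\]
\end{proof}

\section{Complexes: proof of Theorem \ref{A}}

Let $\Gamma$ act on a CAT(0) complex $X$ whose cells have dimension at most $n$. After barycentric subdivisions, we may assume that the complex and the action are simplicial \cite[I.7]{BH}. Each simplex is isometrically embedded, because its straight segments are local geodesics of $X$, and hence geodesics.

\begin{lemma}\label{cx}
\begin{enumerate}
\item[(a)] If the action has almost fixed points, then it has a fixed point.
\item[(b)] A separable subset of $X$ meets only countably many open simplices. In particular $\dim X\le n$.
\item[(c)] Suppose $X$ is piecewise Euclidean. Let $Z$ be a nonempty subset of an unrescaled ultralimit $X_\omega$. Then some nonempty relatively open subset of $Z$ embeds isometrically in $\R^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Barycentric coordinates give an equivariant map from $X$ to $\ell^\infty$ of the vertex set. Since there are finitely many shapes, it is Lipschitz, and uniformly bi-Lipschitz on simplices. Let $t_1(x)\ge t_2(x)\ge\cdots$ be the coordinates of $x$ in decreasing order. Each $t_j$ is a Lipschitz function. Also $t_1\ge1/(n+1)$ and $t_{n+2}=0$.

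(a) For every $x$ there is $j$ with $t_j(x)-t_{j+1}(x)\ge(n+1)^{-2}$. If $\disp(x)$ is small enough, every generator therefore preserves the set of the $j$ vertices with the largest coordinates. So $\Gamma$ has a finite orbit, and it fixes the circumcentre of that orbit.

(b) A vertex with a nonzero coordinate somewhere on the subset has a nonzero coordinate somewhere on a given countable dense subset. So there are only countably many such vertices. The dimension bound follows from the countable sum theorem.

(c) The functions $t_j$ pass to $X_\omega$. Let $j$ be maximal such that $t_j$ is not identically zero on $Z$. Choose $z=(z_l)\in Z$ with $t_j(z)>0$. Let $\sigma_l$ be the simplex spanned by the $j$ vertices with the largest coordinates in $z_l$; it is defined for $\omega$-almost all $l$.

Suppose $z'=(z'_l)\in Z$ is close enough to $z$. Then these $j$ vertices have coordinates at least $t_j(z)/2$ in $z'_l$, for $\omega$-almost all $l$. Since $t_{j+1}(z')=0$, all other coordinates tend to zero. Thus $\lim_\omega d(z'_l,\sigma_l)=0$. So a neighbourhood of $z$ in $Z$ lies in $\lim_\omega\sigma_l$, which is a Euclidean simplex.
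\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose that $n<r_i$ for every $p$-adic factor, and that $\Gamma$ fixes no point of $X$. By Lemma \ref{cx}(a) and Proposition \ref{drift}, some $G_i$ is active. By Corollary \ref{easy}(a), it is real.

\emph{Euclidean cells.}
Choose a restricted root $\alpha$ of $G_i$. Let $H<G_i$ be the connected subgroup given by an $\mathfrak{sl}_2$-triple for $\alpha$. It is closed, it has Lie algebra $\mathfrak{sl}_2(\R)$, and it contains a one-parameter subgroup of $A_i$. If $r_i\ge2$, choose $a\ne e$ in $\exp(\ker\alpha)\subset A_i$. Otherwise choose $a\in A_j$ with $j\ne i$ and $|a|>0$. In both cases $a$ is ergodic and centralises $H$. Proposition \ref{hom} gives $\phi$ and $\delta$. Since $G_i$ is active, $\delta$ is not identically zero.

Apply Lemma \ref{cx}(c) to $\phi(H)$ and use left invariance. We get a neighbourhood $V$ of $e$ in $H$ and a map $\iota:V\to\R^n$ with $\|\iota(v)-\iota(v')\|=\delta(v,v')$. Shrink $V$ so that the affine span $E$ of $\iota(V)$ has the least possible dimension. Then the image of every smaller neighbourhood of $e$ also spans $E$.

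Choose a neighbourhood $V_1$ of $e$ with $V_1^3\subset V$. For $h\in V_1^2$, the map $\iota(v)\mapsto\iota(hv)$, $v\in V_1$, preserves distances. So it extends to a unique isometry $\rho(h)$ of $E$. A point of $E$ is determined by its distances to a spanning set. Hence $\rho(h)\iota(v)=\iota(hv)$ whenever $v,hv\in V$. It follows that $\rho$ is a continuous local homomorphism from $H$ to $\mathrm{Isom}(E)$.

The Lie algebra of $\mathrm{Isom}(E)$ contains no copy of $\mathfrak{sl}_2(\R)$, so $\rho$ is trivial near $e$. Thus $\delta(e,\cdot)$ vanishes near $e$. Since $H$ is connected, $\delta=0$. This is a contradiction.

\emph{Hyperbolic cells.}
By the link condition, $X$ is CAT$(-1)$ after rescaling. By Corollary \ref{easy}(a), $r_i=1$. So $G$ is not simple, and $\Gamma$ has dense image in $G_i$.

Choose $a\neq e$ in $A_i$. Then $G/Q^+=\partial M_i$, so $\xi^+$ is a $\Gamma$-map $\partial M_i\to\partial X$. Choose $w\in G_i$ with $waw^{-1}=a^{-1}$. By \eqref{growth} and \eqref{track}, $\xi^+(gw)=\xi^-(g)$ almost everywhere. The group $G_i$ is transitive on pairs of distinct points of $\partial M_i$. Lemma \ref{opp} therefore shows that almost every pair has distinct images under $\xi^+$.

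Fix three distinct points $\eta_1,\eta_2,\eta_3\in\partial M_i$. For almost every $g\in G_i$, the three points $\xi^+(g\eta_j)$ are distinct. Let $y(g)$ be the projection of the third point to the geodesic joining the first two. This defines a measurable $\Gamma$-map $y:G_i\to X$ with separable image.

By Lemma \ref{cx}(b), the preimage $V'$ of some open simplex $\sigma$ has positive measure. If the image of $\gamma\in\Gamma$ in $G_i$ is close enough to $e$, then $\gamma V'\cap V'$ has positive measure, so $\gamma\sigma=\sigma$. Such elements generate $\Gamma$, because $G_i$ is connected and $\Gamma$ has dense image in it. Thus $\Gamma$ fixes the barycentre of $\sigma$, a contradiction.
\end{proof}

\section{Undistorted orbits: proof of Theorem \ref{C}}

Let $G$ be simple, and suppose there are no almost fixed points. By Proposition \ref{drift}, $G$ is active. By (G1), it suffices to prove that
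\begin{equation}\label{goal}
d(x_0,\gamma x_0)\ge c|\gamma|-C\qquad\text{for all }\gamma\in\Gamma .
\end{equation}

Choose $a\in A$ such that $Q^\pm$ are maximal proper parabolic subgroups and $a$ is central in their common Levi subgroup $L$. Write $Q^\pm=LU^\pm$, where $a^{\mp n}va^{\pm n}\to e$ for $v\in U^\pm$. We keep the notation of Lemma \ref{opp}.

The semisimple rank of $L$ is $\rank G-1\ge1$. So the commutator subgroup $[L,L]$ contains a discrete free group $\Lambda$ of rank two. Let $\Sigma$ consist of $e$, two free generators of $\Lambda$, and their inverses. By (G5), the operator $T=\frac15\sum_{s\in\Sigma}s$ has norm $\theta<1$ on $L_0^2$.

\subsection*{Step 1: normalising the Busemann functions}

Drop the superscript $+$ for the moment. Since $T-1$ is invertible on $L_0^2$, there is $u\in L^2_0$ such that the $L^2_0$-valued cocycle
\[
\kappa_1(q)=\kappa(q)-\chi(q)-(qu-u)
\]
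satisfies $\sum_{s\in\Sigma}\kappa_1(s)=0$. We claim that $\kappa_1=0$. For $l\in L$, the relation $al=la$ gives
\[
\kappa_1(a)+a\kappa_1(l)=\kappa_1(l)+l\kappa_1(a).
\]
Averaging over $l\in\Sigma$ gives $\kappa_1(a)=T\kappa_1(a)$, so $\kappa_1(a)=0$. The same identity now shows that $\kappa_1(l)$ is $a$-invariant. By ergodicity, $\kappa_1$ vanishes on $L$. For $v\in U$ we get $\|\kappa_1(v)\|_2=\|\kappa_1(a^{-n}va^n)\|_2\to0$. This proves the claim.

Put $\beta_g^+=b_g^++u(g)$, and define $\beta_g^-$ in the same way, using $a^{-1}$. These are $1$-Lipschitz functions on $X$. For $\gamma\in\Gamma$, $q\in Q^\pm$ and almost every $g$, they satisfy
\begin{equation}\label{beta}
\beta^\pm_{\gamma g}(\gamma x)=\beta_g^\pm(x),\qquad\beta^\pm_{gq}=\beta_g^\pm-\chi^\pm(q).
\end{equation}

The homomorphism $\chi^\pm$ vanishes on the compact group $K\cap Q^\pm$. So the formula $\tau^\pm(kq)=-\chi^\pm(q)$, for $k\in K$ and $q\in Q^\pm$, defines a continuous function on $G$. By \eqref{beta}, there are measurable functions $\psi^\pm:G/Q^\pm\to\R$ with
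\begin{equation}\label{psi}
\beta_g^\pm(x_0)=\tau^\pm(g)+\psi^\pm(gQ^\pm)\qquad\text{for almost every }g.
\end{equation}

\subsection*{Step 2: the lower tail of $\psi^+$}

Let $\nu$ be the $K$-invariant probability measure on $G/Q^+$. We prove that
\begin{equation}\label{tail}
\int e^{-t\psi^+}d\nu<\infty\qquad\text{for every }t>0 .
\end{equation}

Put $\Theta_g=\beta_g^++\beta_g^-$. Both homomorphisms $\chi^\pm$ vanish on $\Lambda\subset[L,L]$. So for almost every $g$ we have $\Theta_{gw}=\Theta_g$ for all $w\in\Lambda$. For $\eps>0$, set
\[
J_\eps(g)=\inf_{x\in X}\bigl(\Theta_g(x)+\eps\, d(x,f(g))\bigr).
\]
This is a measurable function on $\Omega$, and it is finite almost everywhere by Lemma \ref{opp}. Choose $R_\eps$ such that $\{J_\eps\ge-R_\eps\}$ has measure at least $1/2$.

Let $V\subset G$ be compact. By Lemma \ref{conc}, for all $g\in V$ outside a set of measure at most $C_V\theta^{2n}$, there is $w\in\Sigma^n$ with $J_\eps(gw)\ge-R_\eps$. For these $g$, \eqref{growth} gives
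\[
\Theta_g(x_0)=\Theta_{gw}(x_0)\ge-R_\eps-\eps\, d(x_0,f(gw))\ge-R_\eps-\eps C_V(n+1).
\]
Neither $C_V$ nor $\theta$ depends on $\eps$. Given $t$, choose $\eps$ with $e^{t\eps C_V}\theta^2<1$. Summing over $n$ shows that $\int_Ve^{-t\Theta_g(x_0)}dg<\infty$.

By \eqref{psi}, the function $e^{-t\psi^+(gQ^+)}e^{-t\psi^-(gQ^-)}$ is therefore locally integrable on $G$. The map $g\mapsto(gQ^+,gQ^-)$ is a submersion onto an open subset of $G/Q^+\times G/Q^-$, and this subset projects onto $G/Q^+$. So every point of $G/Q^+$ has a neighbourhood $O^+$ such that $e^{-t\psi^+}e^{-t\psi^-}$ is integrable on $O^+\times O^-$ for some nonempty open set $O^-$. By Fubini's theorem, $e^{-t\psi^+}$ is integrable on $O^+$. Compactness of $G/Q^+$ gives \eqref{tail}.

\subsection*{Step 3: growth of $\tau^+$}

We claim that there are constants $\eta,c_1,C>0$ such that, for every $g\in G$,
\begin{equation}\label{tau}
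\tau^+(gk)\ge c_1|g|-C\quad\text{on a set of $k\in K$ of measure at least $\eta$.}
\end{equation}

Let $\mathfrak u\subset\mathfrak g$ be the Lie algebra of $U^+$. Let $w_0$ span the top exterior power of $\mathfrak u$, inside the corresponding exterior power of $\mathfrak g$. Let $W$ be the span of $Gw_0$, which is also the span of $Kw_0$. Give $W$ a $K$-invariant norm with $\|w_0\|=1$.

The map $q\mapsto\log\|qw_0\|$ is a homomorphism $Q^+\to\R$ that is positive at $a$. So is $-\chi^+$, by Lemma \ref{opp}. Since $Q^+$ is maximal, its continuous homomorphisms to $\R$ form a one-dimensional space. Therefore $\tau^+(g)$ is a positive constant multiple of $\log\|gw_0\|$.

The function $F\mapsto\int_K\|Fkw_0\|\,dk$ is a norm on $\mathrm{End}(W)$. So it is at least $2\eta\|F\|$ for some $\eta>0$, where $\|F\|$ is the operator norm. Since $\|Fkw_0\|\le\|F\|$, we get $\|Fkw_0\|\ge\eta\|F\|$ on a set of measure at least $\eta$. Finally, $W$ is a nontrivial representation of the simple group $G$. The Cartan decomposition gives $\log\|g\|\ge c|g|-C$, and \eqref{tau} follows.

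\subsection*{Step 4: conclusion}

By \eqref{beta}, for almost every $g$,
\[
\beta^+_{\gamma g}(x_0)-\beta_g^+(x_0)=\beta_g^+(\gamma^{-1}x_0)-\beta_g^+(x_0)\le d(x_0,\gamma x_0).
\]
The left side is a function of $gQ^+$. So, by \eqref{psi}, for almost every $k\in K$,
\begin{equation}\label{key}
d(x_0,\gamma x_0)\ge\tau^+(\gamma k)+\psi^+(\gamma kQ^+)-\psi^+(kQ^+).
\end{equation}

Choose $R$ with $\nu\{\psi^+>R\}<\eta/3$. By the chain rule, the density of $\gamma_*\nu$ with respect to $\nu$ is at most $Ce^{C|\gamma|}$. By \eqref{tail}, the set of $k$ with $\psi^+(\gamma kQ^+)<-c_1|\gamma|/2$ thus has measure at most
\[
Ce^{C|\gamma|}\,e^{-tc_1|\gamma|/2}\int e^{-t\psi^+}d\nu .
\]
Fix $t>2C/c_1$. For $|\gamma|$ large, this measure is less than $\eta/3$. Some $k$ then satisfies \eqref{key}, satisfies \eqref{tau} with $g=\gamma$, and avoids both exceptional sets. For this $k$ we get
\[
d(x_0,\gamma x_0)\ge c_1|\gamma|/2-C-R .
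\]
This proves \eqref{goal}, and with it Theorem \ref{C}. \qed

\section{Dimension: proof of Theorem \ref{B}}

We first extend orbit maps using barycentres, in the manner of Besson, Courtois and Gallot \cite{BCG}.

\begin{lemma}\label{ext}
Let $\Gamma$ act on CAT(0) spaces $X_1$ and $X_2$, and suppose the orbit maps $\gamma\mapsto\gamma x_j\in X_j$ are quasi-isometric embeddings. Then there is a locally Lipschitz $\Gamma$-map $\pi:X_1\to X_2$ with the following property. For all $x\in X_1$ and $\gamma\in\Gamma$, both $d(\pi(x),\gamma x_2)$ and the Lipschitz constant of $\pi$ near $x$ are at most $C(1+d(x,\gamma x_1))$.
\end{lemma}

\begin{proof}
Since $\Gamma$ grows at most exponentially, we can choose $t>0$ with
\[
\sum_\gamma e^{-t\,d(x_1,\gamma x_1)/2}\,(1+d(x_2,\gamma x_2))<\infty .
\]
Let the weights $w_\gamma(x)$ be proportional to $e^{-t\,d(x,\gamma x_1)}$, with sum $1$. Let $\pi(x)$ be the barycentre of $\mu_x=\sum_\gamma w_\gamma(x)\delta_{\gamma x_2}$. This map is equivariant, so it suffices to prove the bounds with $\gamma=e$.

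Put $r=d(x,x_1)$. The normalising sum is at least $e^{-tr}$. Hence $w_\gamma(x)\le e^{-t\,d(x_1,\gamma x_1)/2}$ whenever $d(x_1,\gamma x_1)\ge4r$. For all other $\gamma$ we have $d(x_2,\gamma x_2)\le C(1+r)$. Therefore
\[
d(\pi(x),x_2)\le\sum_\gamma w_\gamma(x)\,d(x_2,\gamma x_2)\le C(1+r).
\]
Also $|w_\gamma(x')-w_\gamma(x)|\le(e^{2t\,d(x,x')}-1)w_\gamma(x)$. For $d(x,x')\le1$ this gives
\[
W_1(\mu_x,\mu_{x'})\le\sum_\gamma|w_\gamma(x')-w_\gamma(x)|\,d(x_2,\gamma x_2)\le C(1+r)\,d(x,x').
\]
Now apply (X2).
\end{proof}

\begin{proposition}\label{deg}
Let $G$ be simple and real. If $\Gamma$ acts on a CAT(0) space $X$ and the orbit maps are quasi-isometric embeddings, then $\dim X\ge\dim M$.
\end{proposition}

\begin{proof}
Put $n=\dim M$. By (G1) and Lemma \ref{ext}, there are $\Gamma$-maps $\pi_1:M\to X$ and $\pi_2:X\to M$. Let $\Phi=\pi_2\circ\pi_1$. Both $d(m,\Phi(m))$ and the Lipschitz constant of $\Phi$ near $m$ are at most $C(1+\hgt(m))^2$. By convexity of the metric, the geodesic homotopy $M\times[0,1]\to M$ from the identity to $\Phi$ satisfies a local Lipschitz bound of the same form.

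Pull back the volume form by this homotopy and integrate over $[0,1]$. We obtain a $\Gamma$-invariant $(n-1)$-form $\alpha$ with
\[
d\alpha=(\Jac\Phi-1)\,\vol\quad\text{as distributions},\qquad|\alpha|+|\Jac\Phi|\le C(1+\hgt)^{2n}.
\]
The last function is integrable on $\Gamma\backslash M$, by \eqref{Lp}. The cutoff $\zeta_R=\min(1,\max(0,R-\hgt))$ is $1$-Lipschitz and has compact support in the orbifold $\Gamma\backslash M$. By Stokes' theorem,
\[
\Bigl|\int_{\Gamma\backslash M}\zeta_R\,(\Jac\Phi-1)\Bigr|\le C\int_{\{\hgt\ge R-1\}}|\alpha|\longrightarrow0\qquad\text{as }R\to\infty.
\]
So $\int_{\Gamma\backslash M}\Jac\Phi=\vol(\Gamma\backslash M)>0$. Hence there is a point $m$ at which $\Phi$ is differentiable with invertible derivative.

Rescale $(M,m)$, $(X,\pi_1(m))$ and $(M,\Phi(m))$ by factors tending to infinity, and take ultralimits. The locally Lipschitz maps $\pi_1$ and $\pi_2$ give Lipschitz maps $\R^n\to X_\omega\to\R^n$ whose composite is $d\Phi_m$. The first map is therefore an embedding. By (X1), $\dim X\ge n$.
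\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that $\Gamma$ acts without a fixed point on a CAT(0) space $X$ of finite dimension $n$. We must show that $n\ge\dim M_i$ for some $i$.

We first use a standard rescaling argument. For each $j$ there is $x_j\in X$ such that $\disp\ge\frac12\disp(x_j)$ on the ball of radius $j\disp(x_j)$ about $x_j$. Otherwise, repeatedly halving the displacement would produce a Cauchy sequence converging to a fixed point. Let $X'$ be an ultralimit of the pointed spaces $(X,d/\disp(x_j),x_j)$. Then $\Gamma$ acts on $X'$ with $\disp\ge\frac12$ everywhere, and $\dim X'\le n$ by (X1).

By Proposition \ref{drift}, some $G_i$ is active for the action on $X'$. If $G_i$ is $p$-adic, then $n\ge r_i=\dim M_i$ by Corollary \ref{easy}(a). If $G_i$ is real and $G$ is not simple, then $n\ge\dim M_i$ by Corollary \ref{easy}(b). If $G$ is real and simple, then the orbit maps into $X'$ are quasi-isometric embeddings by Theorem \ref{C}, and $n\ge\dim M$ by Proposition \ref{deg}.
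\end{proof}

\end{document}
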